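\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}

\title[Ergodic theorems for amenable semigroups of operators]{Pointwise ergodic theorems for amenable semigroups of positive operators on $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we unify the ergodic theorems of Dunford--Schwartz and Akcoglu, which concern one positive operator, with that of Lindenstrauss, which concerns amenable groups of transformations. We show that every countable right amenable semigroup carries a sequence of averages which satisfies the maximal inequality and the individual ergodic theorem for all its representations by positive contractions on a classical or noncommutative $L_p$-space, $1<p<\infty$, and on $L_1$ for all its representations by Dunford--Schwartz operators. Such a sequence can be extracted from any one-sided F{\o}lner or Reiter sequence. For cancellative semigroups acting on classical spaces we obtain much weaker sufficient conditions. In particular, the weak type $(1,1)$ inequality holds along every tempered F{\o}lner sequence satisfying a divisibility condition which is void for groups. This condition cannot be omitted: Tempelman's ergodic theorem fails, even for bounded functions, for a commutative semigroup of Markov operators. The proofs use neither dilations nor transference. They rest on a maximal inequality for almost absorbing sequences of operators and on a random chain in the divisibility order of the semigroup.
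\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Birkhoff's ergodic theorem has been generalized in two directions. In the first, time stays one-dimensional and the transformation is replaced by an operator. Dunford and Schwartz \cite{DS} treated simultaneous contractions of $L_1$ and $L_\infty$, and Akcoglu \cite{Ak} treated positive contractions of a single space $L_p$, $1<p<\infty$. Averages of finitely many commuting operators over cubes can be reduced to these cases \cite{DS,Br}. In the second direction one keeps transformations and enlarges the time. Tempelman \cite{Te72} proved the pointwise theorem along regular F{\o}lner sequences in cancellative semigroups (see also \cite[Section 6.4]{Kr}), and Lindenstrauss \cite{Li} proved it along tempered F{\o}lner sequences in amenable groups. Every F{\o}lner sequence has a tempered subsequence, so every amenable group has a pointwise ergodic theorem. For amenable groups of disjointness preserving operators on $L_p$, see \cite{Te15}.

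Both directions have been pursued on von Neumann algebras. The noncommutative Dunford--Schwartz theorem is due to Yeadon \cite{Ye} and Junge and Xu \cite{JX}, and the noncommutative Akcoglu theorem was obtained very recently by Ghorui, Hong and Ray \cite{GHR}. Hong, Liao and Wang \cite{HLW} dealt with groups of polynomial growth, and Cadilhac and Wang \cite{CW} with specially constructed F{\o}lner sequences in amenable groups. Chakraborty, Xia and Zacharias \cite{CXZ} then dominated the averages along a subsequence of a two-sided F{\o}lner sequence by the Ces\`aro means of one Markov operator.

It is natural to look for one theorem covering both directions. The obstacle is that the results for groups rely on invertibility, usually through transference. A single positive contraction of a classical $L_p$-space can be made invertible by a dilation. No such theorem is available for semigroups: it fails for three commuting contractions of a Hilbert space \cite{Pa} and for one contraction of a noncommutative $L_p$-space \cite{JL}. We refer to \cite{HLRX} for a discussion of this obstacle, and for ergodic inequalities in cases where a joint dilation exists. We have not seen the resulting question stated in print in the following form, and we know of no earlier answer to it.

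\begin{Qu}\label{Q}
Let $S$ be a countable amenable semigroup. Is there a sequence of averages on $S$ which converges pointwise for every representation of $S$ by positive contractions on an $L_p$-space, $1<p<\infty$, and on $L_1$ for every representation by Dunford--Schwartz operators? If $S$ is cancellative, does every tempered F{\o}lner sequence have this property?
\end{Qu}

We show that the first answer is yes, also on von Neumann algebras, and that the second is no. We then give a hypothesis which restores Lindenstrauss's theorem. Below, $\M$ is a von Neumann algebra with a normal semifinite faithful trace $\tau$. The remaining notation is explained in Section \ref{PRE}.

\begin{defn}
Let $S$ be a countable semigroup. A sequence $(\mu_n)_{n\ge1}$ of probability measures on $S$ is a \emph{Reiter sequence} if $\|\mu_n*\delta_s-\mu_n\|_1\to0$ for all $s\in S$. It is \emph{rapid} if
\[
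\|\mu_n*\mu_k-\mu_n\|_1\le 4^{-n}\quad(k<n),\qquad \sum_n\|\mu_n*\delta_s-\mu_n\|_1<\infty\quad(s\in S).
\]
Nonempty finite sets $F_n\subseteq S$ form a \emph{F{\o}lner sequence} if $|F_n\setminus F_ns|/|F_n|\to0$ for all $s\in S$.
\end{defn}

By Day's theorem \cite{Day}, $S$ has a Reiter sequence if and only if it is right amenable. The uniform measures on a F{\o}lner sequence form a Reiter sequence, and every Reiter sequence has a rapid subsequence (see Subsection \ref{reps}). Given a representation $(T_s)_{s\in S}$, that is, operators with $T_{st}=T_sT_t$, we put
\[A_n=\sum_{s\in S}\mu_n(s)T_s .\]
Our first main result is the following.

\begin{thm}\label{main}
Let $(\mu_n)$ be a rapid Reiter sequence on a countable semigroup $S$.
\begin{enumerate}
\item[(i)] Let $1<p<\infty$ and let $(T_s)$ be a representation by positive contractions on $L_p(\M)$. Then
\[\|(A_nx)_{n\ge1}\|_{L_p(\M;\ell_\infty)}\le C_p\|x\|_p,\qquad x\in L_p(\M),\]
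where $C_p$ depends only on $p$.
\item[(ii)] Let $(T_s)$ be a representation by Dunford--Schwartz operators on $L_1(\M)$. For $x\in L_1(\M)_+$ and $\lambda>0$ there is a projection $e\in\M$ with
\[\sup_n\|eA_n(x)e\|_\infty\le\lambda,\qquad \tau(1-e)\le 240\,\|x\|_1/\lambda .\]
\end{enumerate}
In both cases $A_nx$ converges bilaterally almost uniformly to a fixed point of the representation, for every $x$ in the space considered.
\end{thm}

No cancellation law is assumed, and invariance is required on one side only. The domination argument of \cite{CXZ} uses both sides. It may well adapt to semigroups with two-sided Reiter sequences, but even simple right amenable semigroups have none (Example \ref{ex:bs}).

Rapid sequences are very sparse; for instance, the intervals $[0,2^n)$ in $\mathbb N_0$ are not rapid. Our other main results allow such geometric growth. They concern a $\sigma$-finite measure space $(\Omega,\nu)$ and a countable monoid $S$ which is right cancellative, meaning that $ug=u'g$ implies $u=u'$. Now $\mu_n$ is the uniform measure on $F_n$, and we write
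\[\widetilde F_n=\{u\in S: ug\in F_n\text{ for some }g\in F_1\cup\dots\cup F_{n-1}\}.\]

\begin{thm}\label{main1}
Let $(F_n)$ be a F{\o}lner sequence in $S$. Assume that there are constants $C,D$ such that
\begin{gather}
|\widetilde F_n|\le C|F_n|\qquad(n\ge1),\label{T}\\
\sum_{n>k}\frac{|F_n\setminus Sg|}{|F_n|}\le D\qquad(k\ge1,\ g\in F_k).\label{D}
\end{gather}
Then for every representation by Dunford--Schwartz operators on $L_1(\Omega)$,
\[\nu\Big(\sup_n|A_nf|>\lambda\Big)\le(16C+8D+4)\frac{\|f\|_1}{\lambda},\qquad f\in L_1(\Omega),\ \lambda>0,\]
and $A_nf$ converges almost everywhere for all $f\in L_p(\Omega)$, $1\le p<\infty$.
\end{thm}

In a group $Sg=S$, so \eqref{D} holds with $D=0$, while \eqref{T} is temperedness. Thus Theorem \ref{main1} contains Lindenstrauss's theorem for countable groups. For a fixed exponent we have the following result, in which temperedness is not assumed.

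\begin{thm}\label{main2}
Let $(F_n)$ be a F{\o}lner sequence in $S$ and let $\varepsilon_j\ge0$ satisfy $\sum_{j\ge1}\varepsilon_j\le D<\infty$. Assume that
\begin{equation}\label{U}
|F_n\setminus F_ng|\le\varepsilon_{n-k}|F_n|\qquad(k<n,\ g\in F_k).
\end{equation}
Let $1<p<\infty$. Then for every representation by positive contractions on $L_p(\Omega)$ and every $f\in L_p(\Omega)$,
\[\Big\|\sup_n|A_nf|\Big\|_p\le C_{p,D}\|f\|_p,\]
and $A_nf$ converges almost everywhere.
\end{thm}

The proofs have three ingredients.
\begin{enumerate}
\item[(i)] \emph{Almost absorbing sequences} (Theorem \ref{strong}). A sequence of positive contractions with $P_nP_k\approx P_n$ for $k<n$ satisfies a maximal inequality. We dualize and telescope $q$-th powers of norms. This scheme is the one used in \cite{GHR} for the powers of one operator, and it goes back to a proof of the dual Doob inequality in \cite{AM}. Here absorption takes the place of the recursion satisfied by powers.
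\item[(ii)] \emph{Selection of dual elements} (Theorem \ref{weak}). For the weak type inequality we work from large scales to small ones, as in the covering lemma of \cite{Li}. There is nothing to cover, so we select positive operators instead of sets.
\item[(iii)] \emph{Random chains} (Lemma \ref{chain}). We draw one point from each $F_n$ and keep a subfamily which is totally ordered by divisibility. Along a chain only successive products of operators occur, as in the simultaneous dilations of \cite{FG}, and the problem has one parameter. Averaging over the chain gives back the $A_n$ up to a constant.
\end{enumerate}

Among the consequences are a weak type bound $O(d\log d)$ for the cube averages of $d$ commuting Dunford--Schwartz operators and an explicit ergodic theorem for infinitely many commuting positive contractions. Finally, \eqref{D} cannot be dropped from Theorem \ref{main1}. By a Markov operator on a probability space we mean a positive operator which fixes the constants and preserves the integral.

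\begin{prop}\label{counter}
There are a submonoid $S$ of $(\mathbb Q_+,+)$, an increasing F{\o}lner sequence in $S$ with $|F_n-F_n|\le4|F_n|$, a representation of $S$ by Markov operators on a probability space, and an indicator function $f$, such that $A_nf$ diverges almost everywhere.
\end{prop}

This sequence is regular in Tempelman's sense, hence tempered. So neither Tempelman's theorem nor Lindenstrauss's extends to semigroups of operators as it stands.

Section \ref{PRE} fixes the notation and deals with mean convergence. Section \ref{ABS} contains the two maximal inequalities for almost absorbing sequences, and Section \ref{AMEN} deduces Theorem \ref{main} from them. In Section \ref{CANC} we construct the random chain and prove Theorems \ref{main1} and \ref{main2}. The examples and the proof of Proposition \ref{counter} are in Section \ref{EXA}.

\section{Preliminaries}\label{PRE}

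\subsection{Noncommutative $L_p$-spaces and maximal norms}
For $1<p<\infty$ we always write $q=p/(p-1)$, and we identify $L_p(\M)^*$ with $L_q(\M)$ through the trace. We use the following facts from \cite[Section 2]{JX}. For a positive sequence, the norm of the Banach space $L_p(\M;\ell_\infty)$ is given by
\begin{equation}\label{dual}
\|(x_n)\|_{L_p(\M;\ell_\infty)}=\sup\Big\{\sum_{n=1}^N\tau(x_nh_n): N\ge1,\ h_n\in L_q(\M)_+,\ \Big\|\sum_{n=1}^Nh_n\Big\|_q\le1\Big\}.
\end{equation}
For any sequence this norm is at most $\sum_n\|x_n\|_p$. If $\M=L_\infty(\Omega)$, it equals $\|\sup_n|x_n|\|_p$.

A sequence $(x_n)$ converges to $x$ \emph{bilaterally almost uniformly} (b.a.u.) if for every $\varepsilon>0$ there is a projection $e$ with $\tau(1-e)<\varepsilon$ and $\|e(x_n-x)e\|_\infty\to0$. In the commutative case this implies almost everywhere convergence. Let $L_p(\M;c_0)$ be the closure of the finite sequences in $L_p(\M;\ell_\infty)$. Its elements converge to $0$ b.a.u.\ \cite[Lemma 6.2]{JX}.

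We also use the inequality $\sum_n\|h_n\|_q^q\le\|\sum_nh_n\|_q^q$ for positive $h_n$ \cite[Proposition 4.6]{FK}, and the following result. It is \cite[Lemma 2.3]{GHR}, where it is derived from \cite[Proposition 4.4]{HLRW}.

\begin{lem}[\cite{GHR,HLRW}]\label{mono}
Let $1<q<\infty$. There is a constant $K_q$ such that, whenever $W_1\ge W_2\ge\dots\ge W_N\ge0$ in $L_q(\M)$, there is $H\in L_p(\M)_+$ with $W_n^{q-1}\le H$ for all $n$ and $\|H\|_p\le K_q\|W_1\|_q^{q-1}$.
\end{lem}

If $\M$ is commutative or $q\le2$, one can simply take $H=W_1^{q-1}$.

A \emph{Dunford--Schwartz operator} is, in this paper, a positive contraction $T$ of $L_1(\M)$ such that $\|Tx\|_\infty\le\|x\|_\infty$ for $x\in L_1(\M)\cap\M$. By interpolation it extends to a positive contraction of $L_p(\M)$ for $1<p<\infty$. Its adjoint $T^*$ is a positive contraction of $\M$, and
\begin{equation}\label{subtrace}
\tau(T^*h)\le\tau(h),\qquad h\in\M_+,
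\end{equation}
because $\tau(eT^*h)=\tau(T(e)h)\le\tau(h)$ for every projection $e$ of finite trace.

\subsection{Representations and mean convergence}\label{reps}
Let $(T_s)$ be a representation of $S$ by contractions, and put $T(\mu)=\sum_s\mu(s)T_s$ for $\mu\in\ell_1(S)$. Then $\|T(\mu)\|\le\|\mu\|_1$ and $T(\mu*\mu')=T(\mu)T(\mu')$. If $\mu$ is the uniform measure on a finite set $F$, then
\begin{equation}\label{folner}
\|\mu*\delta_s-\mu\|_1=2\,|F\setminus Fs|/|F|.
\end{equation}
If $(\mu_n)$ is a Reiter sequence, dominated convergence gives $\|\mu_n*\mu-\mu_n\|_1\to0$ for every probability measure $\mu$. As $S$ is countable, a rapid subsequence can therefore be chosen inductively.

The first part of the next lemma is a case of the mean ergodic theorem of Alaoglu and Birkhoff.

\begin{lem}\label{mean}
Let $1<p<\infty$, let $(T_s)$ be a representation by contractions on $L_p(\M)$ and let $(\mu_n)$ be a Reiter sequence.
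\begin{enumerate}
\item[(i)] The fixed points and the elements $y-T_sy$ span a dense subspace of $L_p(\M)$, and $A_n$ converges strongly to a projection $\E$ onto the fixed points.
\item[(ii)] Suppose that $x\mapsto(A_nx)$ is bounded from $L_p(\M)$ to $L_p(\M;\ell_\infty)$ and that $\sum_n\|\mu_n*\delta_s-\mu_n\|_1<\infty$ for all $s$. Then $A_nx\to\E x$ b.a.u.\ for all $x\in L_p(\M)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that a nonzero $z\in L_q(\M)$ annihilates the subspace. Then $T_s^*z=z$ for all $s$. By strict convexity there is exactly one $x$ in the unit ball of $L_p(\M)$ with $\tau(xz)=\|z\|_q$. Each $T_sx$ has the same property, so $x$ is a fixed point. Hence $\tau(xz)=0$, a contradiction. The convergence follows from
\begin{equation}\label{cob}
\|A_n(y-T_sy)\|_p\le\|\mu_n*\delta_s-\mu_n\|_1\|y\|_p .
\end{equation}

(ii) The map $x\mapsto(A_nx-\E x)_n=(A_n(x-\E x))_n$ is bounded into $L_p(\M;\ell_\infty)$. It vanishes on the fixed points, and by \eqref{cob} it sends $y-T_sy$ into $L_p(\M;c_0)$. By (i), its whole range lies in $L_p(\M;c_0)$.
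\end{proof}

\section{Almost absorbing sequences of positive operators}\label{ABS}

Call a sequence $(P_n)_{n\ge1}$ of operators on a Banach space \emph{almost absorbing} if
\[\|P_nP_k-P_n\|\le4^{-n},\qquad 1\le k<n .\]
We do not assume that the $P_n$ commute or are projections, and nothing is required of $P_kP_n$.

\subsection{The strong type inequality}
We use Klein's inequality in the following form. Suppose that $\sum_i\gamma_is^{\alpha_i}t^{q-\alpha_i}\ge0$ for all $s,t\ge0$, where the sum is finite, $\gamma_i\in\mathbb R$ and $0\le\alpha_i\le q$. Then
\begin{equation}\label{klein}
\sum_i\gamma_i\,\tau(a^{\alpha_i}b^{q-\alpha_i})\ge0,\qquad a,b\in L_q(\M)_+,
\end{equation}
with the convention $a^0=b^0=1$. For $a,b$ with finite spectrum this holds because $\tau(ef)\ge0$ for any two projections. The general case follows by spectral approximation and H\"older's inequality.

\begin{lem}\label{incr}
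Let $W_1\ge\dots\ge W_{N+1}=0$ in $L_q(\M)$, and let $h_1,\dots,h_N\in L_q(\M)_+$ satisfy $\|\sum_nh_n\|_q\le1$. Then
\[\sum_{n=1}^N\big(\|h_n+W_{n+1}\|_q^q-\|W_{n+1}\|_q^q\big)\le c_q(1+\|W_1\|_q)^{q-1},\]
where $c_q$ depends only on $q$.
\end{lem}

\begin{proof}
Let $a,b\in L_q(\M)_+$ and $c=a+b$. From $s^q-t^q\le q(s-t)s^{q-1}$ and \eqref{klein} we get the known estimate (see \cite[Lemma 10]{SZ})
\[\|c\|_q^q-\|a\|_q^q\le q\,\tau(bc^{q-1}).\]
So it is enough to bound $\Sigma=\sum_n\tau\big(h_n(h_n+W_{n+1})^{q-1}\big)$. Put $h=\sum_nh_n$. If $q\le2$, the function $t^{q-1}$ is operator monotone, and $\Sigma\le\tau(h(h+W_1)^{q-1})\le(1+\|W_1\|_q)^{q-1}$.

Let $q>2$. Apply \eqref{klein} to the pair $(c,a)$ and the inequality
\[(s-t)(s^{q-1}-t^{q-1})\le(q-1)(s-t)^2(s^{q-2}+t^{q-2}).\]
By the trace property, the result is
\[\tau(bc^{q-1})-\tau(ba^{q-1})\le(q-1)\big(\tau(c^{q-2}b^2)+\tau(a^{q-2}b^2)\big).\]
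Next apply \eqref{klein} to the pairs $(c,b)$ and $(a,b)$ and the inequality $s^{q-2}t^2\le\varepsilon s^{q-1}t+\varepsilon^{2-q}t^q$, with $\varepsilon=1/(2q-2)$. After rearranging we obtain
\[\tau(bc^{q-1})\le3\,\tau(ba^{q-1})+2(2q-2)^{q-1}\|b\|_q^q .\]
Take $a=W_{n+1}$, $b=h_n$ and sum over $n$. With $H$ from Lemma \ref{mono},
\[\Sigma\le3\,\tau(hH)+2(2q-2)^{q-1}\le3K_q\|W_1\|_q^{q-1}+2(2q-2)^{q-1}.\qedhere\]
\end{proof}

\begin{thm}\label{strong}
Let $1<p<\infty$ and let $(P_n)$ be an almost absorbing sequence of positive contractions on $L_p(\M)$. Then $\|(P_nx)\|_{L_p(\M;\ell_\infty)}\le C_p\|x\|_p$ for all $x\in L_p(\M)$.
\end{thm}

\begin{proof}
It suffices to consider $x\ge0$. Let $h_1,\dots,h_N$ be as in \eqref{dual}, and put
\[W_n=\sum_{m=n}^NP_m^*h_m,\qquad W_{N+1}=0,\qquad w=\|W_1\|_q .\]
Since $\sum_n\tau(P_n(x)h_n)=\tau(xW_1)$, we have to bound $w$. The sequence $(W_n)$ is positive and decreasing, and
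\[W_n=P_n^*(h_n+W_{n+1})+\sum_{m>n}(P_m-P_mP_n)^*h_m .\]
Hence $\|W_n\|_q\le\|h_n+W_{n+1}\|_q+4^{-n}$. As $\|W_n\|_q\le w$, it follows that
\[\|W_n\|_q^q\le\|h_n+W_{n+1}\|_q^q+q\,4^{-n}w^{q-1}.\]
Subtract $\|W_{n+1}\|_q^q$ from both sides and sum over $n$. The left side telescopes, and Lemma \ref{incr} gives $w^q\le(c_q+q)(1+w)^{q-1}$. This bounds $w$ in terms of $q$.
\end{proof}

\subsection{The weak type inequality}

\begin{thm}\label{weak}
Let $(P_n)$ be a sequence of Dunford--Schwartz operators which is almost absorbing on $L_1(\M)$. For $x\in L_1(\M)_+$ and $\lambda>0$ there is a projection $e$ with $\sup_n\|eP_n(x)e\|_\infty\le\lambda$ and $\tau(1-e)\le240\|x\|_1/\lambda$.
\end{thm}

\begin{proof}
For $0\le n<m$ put $P_{m,n}=P_mP_{m-1}\cdots P_{n+1}$, and put $P_{n,n}=I$. The identity $P_{m,n}-P_m=\sum_{n<j<m}(P_mP_j-P_m)P_{j-1,n}$ shows that
\begin{equation}\label{prod}
\|P_{m,n}-P_m\|\le(m-1)4^{-m}\le2^{-m-2},\qquad 0\le n<m.
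\end{equation}

\emph{Step 1: selection.} Fix $N$ and put $V_N=0$. Suppose that $1\le n\le N$ and that $V_n\in\M$ with $0\le V_n\le1$ has been defined. Put
\[b_n=1-V_n,\qquad a_n=b_n+2^{-n},\qquad \mathcal H_n=\{h\in\M:0\le h\le a_n,\ \lambda\tau(h)\le\tau(hP_nx)\}.\]
The set $\mathcal H_n$ contains $0$, and $\tau\le2\|x\|_1/\lambda$ on it. Choose $h_n\in\mathcal H_n$ with $\tau(h_n)\ge\frac12\sup_{\mathcal H_n}\tau$. Write $h_n=a_n^{1/2}c_na_n^{1/2}$ with $0\le c_n\le1$, and define
\[k_n=b_n^{1/2}c_nb_n^{1/2},\qquad V_{n-1}=P_n^*(k_n+V_n).\]
Since $0\le k_n\le1-V_n$, we have $0\le V_{n-1}\le1$, and the construction continues down to $V_0$. As $b_n\le a_n$, we have $\tau(k_n)\le\tau(h_n)$. The element $d_n=a_n^{1/2}-b_n^{1/2}$ satisfies $0\le d_n\le2^{-n/2}$, so
\begin{equation}\label{hk}
h_n\le2k_n+2d_nc_nd_n\le2k_n+2^{1-n}.
\end{equation}

\emph{Step 2: the total mass.} The recursion gives $V_n=\sum_{m>n}P_{m,n}^*k_m$, with $0\le k_m\le1$. Thus \eqref{prod} yields
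\begin{equation}\label{almostmono}
V_n\le V_0+2^{-n},\qquad \sum_nP_n^*k_n\le V_0+\tfrac14 .
\end{equation}
Together with \eqref{hk}, this gives $\sum_nP_n^*h_n\le5$. By the definition of $\mathcal H_n$,
\begin{equation}\label{mass}
\lambda\sum_n\tau(h_n)\le\tau\Big(x\sum_nP_n^*h_n\Big)\le5\|x\|_1 .
\end{equation}

\emph{Step 3: the projection.} Let $f=\chi_{[0,1/2]}(V_0)$. By \eqref{subtrace},
\[\tau(1-f)\le2\tau(V_0)\le2\sum_n\tau(k_n)\le2\sum_n\tau(h_n).\]
By \eqref{almostmono}, $\frac12f\le1-V_0\le a_n$ for every $n$. Let $f_n=\chi_{(\lambda,\infty)}(fP_n(x)f)$. Then $f_n\le f$ and $\lambda\tau(f_n)\le\tau(f_nP_nx)$. So $\frac12f_n\in\mathcal H_n$, and therefore $\tau(f_n)\le4\tau(h_n)$. In view of \eqref{mass}, the projection $e_N=\bigwedge_{n\le N}(f-f_n)$ satisfies
\[e_NP_n(x)e_N\le\lambda\quad(n\le N),\qquad\tau(1-e_N)\le30\|x\|_1/\lambda .\]

\emph{Step 4: passage to the limit.} We argue as in \cite{Ye}. Let $y$ be a weak$^*$ cluster point of $(e_N)$ and let $e=\chi_{[1/2,1]}(y)$. Lower semicontinuity of the trace gives $\tau(1-e)\le2\tau(1-y)\le60\|x\|_1/\lambda$. Let $z$ be a bounded spectral truncation of $P_nx$. Then $\|z^{1/2}e_N\|_\infty^2\le\lambda$ for $N\ge n$, so $\|z^{1/2}y\|_\infty^2\le\lambda$. Since $e=yv$ with $\|v\|_\infty\le2$, we get $eze\le4\lambda$, and hence $eP_n(x)e\le4\lambda$. It remains to replace $\lambda$ by $\lambda/4$.
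\end{proof}

\section{Ergodic theorems for amenable semigroups}\label{AMEN}

\begin{proof}[Proof of Theorem \ref{main}]
We have $A_nA_k-A_n=T(\mu_n*\mu_k-\mu_n)$, so $(A_n)$ is almost absorbing. The two maximal inequalities are therefore Theorems \ref{strong} and \ref{weak}. The convergence in case (i) follows from Lemma \ref{mean}.

In case (ii), we apply case (i) on $L_2(\M)$. The limit projection $\E$ is positive, and $\|\E x\|_1\le\|x\|_1$ for $x\in L_1\cap L_2$ because the same is true of each $A_n$. So $\E$ extends to a positive contraction of $L_1(\M)$ whose range consists of fixed points.

Let $x\in L_1(\M)_+$ and $\varepsilon>0$. Write $x=x_j+y_j$ with $x_j\in L_1\cap L_2$, $y_j\ge0$ and $\|y_j\|_1\le\varepsilon4^{-j}$. Note that
\[\pm(A_ny_j-\E y_j)\le A_n(y_j+\E y_j).\]
The weak type inequality with $\lambda=2^{-j}$ gives projections $e_j$ with
\[\tau(1-e_j)\le480\,\varepsilon2^{-j},\qquad\sup_n\|e_j(A_ny_j-\E y_j)e_j\|_\infty\le2^{-j}.\]
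The $L_2$ case gives projections $e_j'$ with $\tau(1-e_j')\le\varepsilon2^{-j}$ and $\|e_j'(A_nx_j-\E x_j)e_j'\|_\infty\to0$ as $n\to\infty$. For $e=\bigwedge_{j\ge1}(e_j\wedge e_j')$ we get $\tau(1-e)\le481\varepsilon$ and $\|e(A_nx-\E x)e\|_\infty\to0$. The general case follows by linearity.
\end{proof}

\section{Ergodic theorems for cancellative semigroups}\label{CANC}

In this section $S$ is a right cancellative monoid and the operators act on functions on $(\Omega,\nu)$. Write $g\preceq s$ if $s\in Sg$. In this case, let $s/g$ be the unique $u\in S$ with $ug=s$. The relation $\preceq$ is transitive, and
\begin{equation}\label{cocycle}
T_{t/g}^*=T_{s/g}^*\,T_{t/s}^*\qquad\text{if }g\preceq s\preceq t .
\end{equation}
We put $F_0=\{1_S\}$.

\subsection{A random chain}
In the next lemma $T_s^*$ acts on $L_q(\Omega)$, where $q=\infty$ is allowed.

\begin{lem}\label{chain}
Assume \eqref{D} and put $\theta=1/(1+2D)$. Let $h_1,\dots,h_N\in L_q(\Omega)_+$. There are functions $V_n(g)\in L_q(\Omega)_+$, for $0\le n\le N$ and $g\in F_n$, with the following properties.
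\begin{enumerate}
\item[(a)] $\displaystyle V_0(1_S)\ge\frac\theta2\sum_{m=1}^NA_m^*h_m$.
\item[(b)] $\displaystyle V_n(g)\le2\theta\sum_{n<m\le N}\frac1{|F_m|}\sum_{u:\,ug\in F_m}T_u^*h_m$.
\item[(c)] For each $(n,g)$ there are numbers $\pi(m,s)\ge0$, with sum at most $1$, such that
\[V_n(g)=\sum_{n<m\le N}\ \sum_{s\in F_m\cap Sg}\pi(m,s)\,T_{s/g}^*\big(h_m+V_m(s)\big).\]
\end{enumerate}
\end{lem}

\begin{proof}
Take independent random variables $\xi_1,s_1,\dots,\xi_N,s_N$, where $s_m$ is uniform on $F_m$ and $\xi_m\in\{0,1\}$ equals $1$ with probability $\theta$. For $g\in F_n$ consider the event
\[\Gamma_n(g)=\{g\preceq s_m\text{ for all }m>n\text{ with }\xi_m=1\}.\]
It depends only on the variables with index greater than $n$. By \eqref{D} and a union bound, $\mathbb P(\Gamma_n(g))\ge1-\theta D\ge\frac12$. The event $\Gamma_0(1_S)$ is certain.

Say that the index $m$ is \emph{kept} if $\xi_m=1$ and $\Gamma_m(s_m)$ occurs. Let $\mathbb P_{n,g}$ and $\mathbb E_{n,g}$ denote probability and expectation conditioned on $\Gamma_n(g)$. Define
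\[V_n(g)=\mathbb E_{n,g}\sum_{m>n,\ m\text{ kept}}T_{s_m/g}^*h_m .\]

For $s\in F_m$ we have
\[\mathbb P(m\text{ is kept},\ s_m=s)=\frac{\theta}{|F_m|}\,\mathbb P(\Gamma_m(s))\ge\frac{\theta}{2|F_m|},\]
which proves (a). For $m>n$, the probability $\mathbb P_{n,g}(\xi_m=1,\ s_m=s)$ is at most $2\theta/|F_m|$, and it vanishes unless $s\in F_m\cap Sg$. This proves (b).

To prove (c), fix $m>n$ and $s\in F_m\cap Sg$. Let $B(m,s)$ be the event that $\Gamma_n(g)$ occurs, that $m$ is the first kept index after $n$, and that $s_m=s$. These events are disjoint; put $\pi(m,s)=\mathbb P_{n,g}(B(m,s))$.

Suppose that $\xi_m=1$, $s_m=s$ and $\Gamma_m(s)$ occurs. By transitivity, any element $\preceq s$ is then $\preceq s_l$ for all $l>m$ with $\xi_l=1$. So whether $\Gamma_n(g)$ occurs, and which of the indices between $n$ and $m$ are kept, is decided by the variables with index at most $m$. Hence $B(m,s)$ is the intersection of $\Gamma_m(s)$ with an event depending only on those variables. By independence, the variables with index greater than $m$ have the same law given $B(m,s)$ as under $\mathbb P_{m,s}$. By \eqref{cocycle}, the conditional expectation given $B(m,s)$ of the sum defining $V_n(g)$ is thus $T_{s/g}^*(h_m+V_m(s))$. Outside the events $B(m,s)$ that sum is empty, and (c) follows.
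\end{proof}

\subsection{Dunford--Schwartz operators}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume $f\ge0$ and $C>0$. Fix $N$. The set $E=\{\max_{n\le N}A_nf>\lambda\}$ has finite measure. Split it into disjoint sets $E_1,\dots,E_N$ with $A_nf>\lambda$ on $E_n$. Put
\[U=2\theta\sum_{m=1}^N\frac1{|F_m|}\sum_{u\in\widetilde F_m}T_u^*\chi_{E_m}.\]
By \eqref{T} and \eqref{subtrace}, $\int U\,d\nu\le2\theta C\,\nu(E)$. Let $h_n$ be the indicator function of $E_n\cap\{U\le4\theta C\}$. Chebyshev's inequality gives
\[\sum_n\int h_n\,d\nu\ge\tfrac12\nu(E).\]

Apply Lemma \ref{chain} to these $h_n$, and put $L=1+4\theta C$. We claim that $h_n+V_n(g)\le L$ for all $0\le n\le N$ and $g\in F_n$, where $h_0=0$. Suppose that this holds for all indices greater than $n$. By (c), $V_n(g)\le L$, which proves the claim at the points where $h_n=0$. At a point where $h_n=1$ we have $n\ge1$, and (b) gives $V_n(g)\le U\le4\theta C$. So the claim holds there too, and it follows for all $n$ by downward induction.

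By (a) we conclude that $\sum_nA_n^*h_n\le2L/\theta$. Therefore
\[\frac\lambda2\,\nu(E)\le\sum_n\int h_nA_nf\,d\nu=\int f\sum_nA_n^*h_n\,d\nu\le\frac{2L}\theta\|f\|_1 .\]
Since $4L/\theta=16C+8D+4$, the weak type inequality follows on letting $N\to\infty$.

By Marcinkiewicz interpolation, $\sup_n|A_nf|$ is bounded on $L_p$ for $1<p<\infty$. For $y\in L_1\cap L_\infty$, \eqref{folner} gives $\|A_n(y-T_sy)\|_\infty\to0$. So by Lemma \ref{mean}(i), $A_nf$ converges almost everywhere for $f$ in a dense subspace of $L_2$. The Banach principle extends the convergence to $L_2$, and then from $L_2\cap L_p$ to $L_p$ for $1\le p<\infty$.
\end{proof}

\subsection{Positive contractions on a single $L_p$-space}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $F_ng\subseteq Sg$, condition \eqref{U} implies \eqref{D}. Let $h_1,\dots,h_N\in L_q(\Omega)_+$ with $\|\sum_nh_n\|_q\le1$, and put $W=\sum_nA_n^*h_n$ and $w=\|W\|_q$. By \eqref{dual} it suffices to bound $w$.

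Apply Lemma \ref{chain}. Let $1\le n<m$ and $g\in F_n$. If $ug\in F_m$ and $u\notin F_m$, then $ug\in F_m\setminus F_mg$ by cancellation. So there are at most $\varepsilon_{m-n}|F_m|$ such elements $u$, and (b) gives
\begin{equation}\label{err}
V_n(g)\le2W+2r_n(g),\qquad r_n(g)\ge0,\qquad\|r_n(g)\|_q\le\rho_n:=\sum_{m>n}\varepsilon_{m-n}\|h_m\|_q .
\end{equation}
As $\sum_m\|h_m\|_q^q\le1$, Young's convolution inequality yields $\sum_n\rho_n^q\le D^q$. For $1\le m\le N$ put
\[\Delta_m=\max_{s\in F_m}\big(\|h_m+V_m(s)\|_q^q-\|V_m(s)\|_q^q\big)\ge0 .\]
By (c), convexity and the contractivity of the $T_u^*$,
\[\|V_n(g)\|_q^q\le\sum_{m,s}\pi(m,s)\big(\Delta_m+\|V_m(s)\|_q^q\big).\]
Downward induction on $n$ gives $\|V_n(g)\|_q^q\le\sum_{m>n}\Delta_m$. On the other hand, by \eqref{err} and H\"older's inequality,
\begin{align*}
\Delta_m&\le q\max_{s\in F_m}\int h_m\big(h_m+V_m(s)\big)^{q-1}d\nu\\
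&\le q\,3^{q-1}\Big(\|h_m\|_q^q+\int h_m(2W)^{q-1}d\nu+\|h_m\|_q(2\rho_m)^{q-1}\Big).
\end{align*}
We sum over $m$, apply H\"older's inequality again, and use (a). This gives
\[(\theta w/2)^q\le\|V_0(1_S)\|_q^q\le q\,3^{q-1}\big(1+(2w)^{q-1}+(2D)^{q-1}\big).\]
Hence $w$ is bounded in terms of $p$ and $D$.

For the convergence we check the summability condition of Lemma \ref{mean}(ii). Let $s\in S$. By the F{\o}lner property there are $k$ and $a,b\in F_k$ with $as=b$. For $n>k$, \eqref{folner} and \eqref{U} give
\[\|\mu_n*\delta_s-\mu_n\|_1\le\|(\mu_n-\mu_n*\delta_a)*\delta_s\|_1+\|\mu_n*\delta_b-\mu_n\|_1\le4\varepsilon_{n-k},\]
which is summable in $n$.
\end{proof}

\section{Examples and a counterexample}\label{EXA}

\subsection{Explicit F{\o}lner sequences}
In the three examples below, $ug\in F_n$ implies $u\in F_n$, so \eqref{T} holds with $C=1$. Since \eqref{U} implies \eqref{D}, both Theorem \ref{main1} and Theorem \ref{main2} apply once \eqref{U} is checked.

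\begin{exa}[Cubes]
Let $S=\mathbb N_0^d$ with $d\ge2$, and let $Q_r=\{0,\dots,r-1\}^d$. Put $r_j=\lfloor(1+1/d)^j\rfloor$ for $j\ge0$. Each $Q_r$ is contained in some $Q_{r_j}$ with $|Q_{r_j}|\le3|Q_r|$. Let $J$ be the least integer with $(1+1/d)^J\ge4d$, so that $J=O(d\log d)$. Then $r_{j+lJ}\ge(4d)^lr_j$. Hence, when $j$ runs through a residue class modulo $J$, the cubes $Q_{r_j}$ satisfy \eqref{U} with $\varepsilon_l=4^{-l}$. Adding up the $J$ classes, we obtain two bounds for the maximal operator over all the cubes $Q_r$.
\begin{itemize}
\item For $d$ commuting Dunford--Schwartz operators its weak type $(1,1)$ constant is $O(d\log d)$. This is the order found by Stein and Str\"omberg \cite{SS} for symmetric convex bodies in $\mathbb R^d$.
\item For $d$ commuting positive contractions of $L_p(\Omega)$ its norm is $O_p((d\log d)^{1/p})$. Iterating Akcoglu's inequality gives $q^d$.
\end{itemize}
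\end{exa}

\begin{exa}[Infinitely many commuting operators]
Let $S$ be the multiplicative monoid of positive integers. A representation is a sequence of commuting operators, one for each of the primes $p_1<p_2<\cdots$. Let $L_n=2^nn!$ and let $F_n$ be the set of divisors of $(p_1\cdots p_n)^{L_n}$. For $g\in F_k$ and $k<n$ we have $|F_n\setminus F_ng|/|F_n|\le kL_k/L_n\le2^{k-n}$. Here the number of operators involved in $A_n$ is unbounded, so iteration of the one-parameter inequality gives nothing.
\end{exa}

\begin{exa}[A one-sided amenable semigroup]\label{ex:bs}
Let $S=\mathbb N_0^2$ with the product
\[(i,j)(i',j')=(i+2^ji',j+j').\]
Two operators with $YX=X^2Y$ define a representation $T_{(i,j)}=X^iY^j$. The right ideals $(0,1)S$ and $(1,1)S$ are disjoint, so $S$ is not left amenable and has no two-sided Reiter sequence. Let
\[F_n=\{(i,j):i<16^{2^n},\ j<2^n\}.\]
For $g=(i',j')\in F_k$ and $k<n$ we have $i'<4^{2^n}$ and $j'<2^k$. Therefore
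\[\frac{|F_n\setminus F_ng|}{|F_n|}=\frac{|\{u\in F_n:ug\notin F_n\}|}{|F_n|}\le\frac{j'}{2^n}+\frac{2^{2^n}i'}{16^{2^n}}\le2^{k-n+1}.\]
In particular, if $X$ and $Y$ are Dunford--Schwartz operators, then $A_nf$ converges almost everywhere for every $f\in L_1(\Omega)$.
\end{exa}

\subsection{Failure of Tempelman's theorem for Markov operators}
The idea is to arrange long stretches of indices $n$ along which a fixed proportion of $F_n$ consists of new elements. The relations of the semigroup will leave these elements free to act by arbitrary shifts.

\begin{proof}[Proof of Proposition \ref{counter}]
Put $\mathbb D_n=2^{-n}\mathbb Z$ and $a_0=M_0=0$. For $i\ge1$ put
\[K_i=2^{i+4},\qquad a_i=a_{i-1}+K_i,\qquad M_i=(i+1)!\,.\]
The set
\[S=\bigcup_{i\ge0}\{s\in\mathbb D_{a_i}:s\ge M_i\}\]
is an additive monoid, and
\begin{equation}\label{small}
s\in S,\ s<M_i\quad\Longrightarrow\quad s\in\mathbb D_{a_{i-1}} .
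\end{equation}

\emph{The F{\o}lner sequence.} For $a_{i-1}<n\le a_i$ let $F_n=S\cap\mathbb D_n\cap[0,2M_i)$. These sets increase to $S$. Since $F_n\supseteq\mathbb D_n\cap[M_i,2M_i)$, we have
\[2^nM_i\le|F_n|\le2^{n+1}M_i,\qquad|F_n-F_n|\le|\mathbb D_n\cap(-2M_i,2M_i)|\le4|F_n|.\]
Let $s\in S$, and take $i$ so large that $s\in\mathbb D_{a_{i-1}}$. Let $t\in F_n$. If $t\ge M_i+s$, then $t-s\in F_n$. By \eqref{small}, the same is true if $M_{i-1}+s\le t<M_i$. Hence $|F_n\setminus(F_n+s)|\le2^n(M_{i-1}+2s)=o(|F_n|)$.

\emph{The representation.} Let $\Omega_i=(\mathbb Z/K_i\mathbb Z)\times[0,2M_i)$ with the uniform probability. For $s\in S$ put $\sigma_i(s)=n \bmod K_i$ if $s\in\mathbb D_n\setminus\mathbb D_{n-1}$ with $a_{i-1}<n\le a_i$, and put $\sigma_i(s)=0$ otherwise. This depends only on the class of $s$ modulo $\mathbb D_{a_{i-1}}$. Define a Markov operator on $\Omega_i$ by
\[T_s^{(i)}\varphi(y,c)=\begin{cases}\varphi(y+\sigma_i(s),\,c+s)&\text{if }c+s<2M_i,\\[2pt] K_i^{-1}\sum_z\varphi(z,\,c+s\bmod2M_i)&\text{otherwise.}\end{cases}\]
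We check that $T_s^{(i)}T_t^{(i)}=T_{s+t}^{(i)}$ at a point $(y,c)$. If $c+s+t\ge2M_i$, at least one of the two steps averages over the first coordinate, and the two sides agree. If $c+s+t<2M_i$, neither step averages, and one of $s,t$ is less than $M_i$. By \eqref{small} it lies in $\mathbb D_{a_{i-1}}$, so $\sigma_i(s+t)=\sigma_i(s)+\sigma_i(t)$, and again the two sides agree. The product kernels $T_s=\bigotimes_iT_s^{(i)}$ therefore form a representation of $S$ by Markov operators on $\Omega=\prod_{i\ge1}\Omega_i$.

\emph{Divergence.} Let $f$ be the indicator function of $\{y_i=0\text{ for some }i\}$. Then $\int f\le\sum_iK_i^{-1}=\frac1{16}$. If $\varphi$ depends only on $y_1,\dots,y_j$, then $T_s\varphi=\int\varphi$ for all $s\ge2M_j$. The function $f$ is an $L_1$-limit of such functions, and the proportion of $F_n$ below any fixed bound tends to $0$. So $A_nf\to\int f$ in $L_1$, and
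\[\liminf_nA_nf\le\tfrac1{16}\quad\text{almost everywhere.}\]

Now consider a point of $\Omega$ and an index $i$ with $c_i<M_i/2$. There is $n\in(a_{i-1},a_i]$ with $y_i+n=0$ modulo $K_i$. The set $(\mathbb D_n\setminus\mathbb D_{n-1})\cap[M_i,3M_i/2)$ lies in $F_n$ and has $2^{n-2}M_i\ge|F_n|/8$ elements. For each of its elements $s$ we have $c_i+s<2M_i$ and $y_i+\sigma_i(s)=0$, so $T_sf=1$ at our point. Thus $A_nf\ge\frac18$ there. The events $\{c_i<M_i/2\}$ are independent and have probability $\frac14$. By the Borel--Cantelli lemma,
\[\limsup_nA_nf\ge\tfrac18\quad\text{almost everywhere.}\qedhere\]
\end{proof}

\end{document}
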